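\documentclass[a4paper]{amsart}
\usepackage{amssymb,fullpage,hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\sP}{\mathsf P}
\newcommand{\sK}{\mathsf K}
\newcommand{\sG}{\mathsf G}
\newcommand{\sO}{\mathsf O}
\newcommand{\BV}{\mathsf{BV}}
\newcommand{\Lie}{\mathsf{Lie}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Mob}{\mathrm M}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\grt}{\mathfrak{grt}_1}
\DeclareMathOperator*{\hocolim}{hocolim}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
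\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title{Graph cohomology and the moduli spaces of connected sums of $S^1\times S^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the highest degree in which the moduli space of the once-punctured connected sum of $g$ copies of $S^1\times S^2$ has rational homology. For $g=3,5$ and all $g\geq 7$ it is $8g-4$, and the homology in this degree contains the weight $g$ part of the Grothendieck--Teichm\"uller Lie algebra. More generally, we embed the whole cohomology of Kontsevich's commutative graph complex into the homology of these moduli spaces. The upper bound comes from a vanishing theorem for the graph complex of the Poisson operad. The embedding comes from a Gysin map relating Schottky groups acting on $S^3$ and on $S^2$.
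\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The closed 3-manifolds $U_g=(S^1\times S^2)^{\# g}$ are the three-dimensional counterparts of the surfaces of genus $g$. Smooth $U_g$-bundles with a trivialized disk subbundle are classified by the moduli space
\[
\cN_g:=B\Diff_\partial(U_g\setminus \mathring D^3).
\]
Boyd, Bregman and Steinebrunner \cite{BBS1}, proving a conjecture of Kontsevich, showed that $\cN_g$ has the homotopy type of a finite complex. This leaves two basic questions about its homology.
\medskip

Question 1: What is the highest degree in which $\cN_g$ has rational homology?

\smallskip

Question 2: Which classes are there in high degrees, and how many?

\medskip

For surfaces and handlebodies such questions have led to graph complexes, see Table~\ref{tab:overview}. For $U_g$ much less is known. Hatcher has announced a computation of the stable homology, which concerns degrees that are small compared to $g$. The closest earlier work is \cite{BBS2}, where a spectral sequence for the cohomology of $B\Diff^+(U_g)$ is constructed and evaluated for $g=2$. Its authors point out that little is known for larger $g$, and that already the $E_2$-page is hard to determine, since its bottom row is the cohomology of $\mathrm{Out}(F_g)$. We work at the opposite end of the corresponding spectral sequence for $\cN_g$.

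\begin{table}[h]
\begin{tabular}{|l|l|l|}
\hline
\bf Space & \bf No rational homology above & \bf Graph cohomology classes\\
\hline
$\cM_{g,1}$ & $4g-4$ \cite{Harer,CFP} & \cite{CGP1,CGP2}\\
\hline
$B$(pointed handlebody group) & $4g-3$ \cite{Hirose} & \cite{HP,BBW}\\
\hline
$\cN_g$ & $8g-4$, Theorem \ref{thm:vanishing} & Theorem \ref{thm:embedding}\\
\hline
\end{tabular}
\caption{\label{tab:overview} High degree homology of some moduli spaces of genus $g\geq 2$.}
\end{table}

\subsection{Results about the homology of $\cN_g$}

All homology is taken with rational coefficients. Our first result is the analogue for $U_g$ of the vanishing theorems of Harer and Church--Farb--Putman.

\begin{thm}\label{thm:vanishing}
For $g\geq 2$ and $k>8g-4$ we have $H_k(\cN_g)=0$.
\end{thm}

Let $\sG_g$ be Kontsevich's (even) commutative graph complex of genus $g$, and let $\sG_{g,1}$ be its version with one leg. We grade both by the number of edges. The cohomology of $\sG_g$ is a direct summand of that of $\sG_{g,1}$, see Section \ref{sec:graphs}. Our second result is the analogue of the theorem of Chan--Galatius--Payne.

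\begin{thm}\label{thm:embedding}
For $g\geq 2$ and every $e$ there is an injection
\[
H^e(\sG_{g,1})\hookrightarrow H_{10g-4-e}(\cN_g).
\]
\end{thm}

For handlebodies the corresponding statement follows from a weight decomposition, coming from Hodge theory \cite{HP} or from the formality of the framed little 2-disks operad \cite{Gia,BBW}. Neither argument applies directly in our case, since $\cN_g$ is built from the framed little 3-disks operad, which is not formal \cite{KW}. We instead construct a map of spectral sequences from the 3-dimensional to the 2-dimensional situation, and show that it is an isomorphism on the top rows.

\subsection{Results on the Poisson graph complex}

Theorem \ref{thm:vanishing} requires control over all the rows. These are described by the complexes $\sK^j_g(W)$ of genus $g$ graphs with one leg, whose vertices are decorated by the Poisson operad with $j$ Lie brackets in total. Here $W$ is a representation of $\GL_g(\Z)$, serving as a coefficient system.

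\begin{thm}\label{thm:poisson}
For all $g\geq 1$, $j\geq 0$ and $W$ we have $H_e(\sK_g^j(W))=0$ for $e<2g-1-j$.
\end{thm}

For $j=0$ and trivial $W$ this is a known bound for the commutative graph complex \cite{Willwacher,CGP2}. The theorem says that every bracket lowers that bound by at most one.

\subsection{Corollaries}

Together with the theorems of Willwacher and Brown on $\sG_g$, the above results answer Question 1 in all but three genera.

\begin{cor}\label{cor:top}
For $g\geq 2$ the weight $g$ part of the Grothendieck--Teichm\"uller Lie algebra $\grt$ embeds into $H_{8g-4}(\cN_g)$. In particular, for $g=3$, $g=5$ and all $g\geq 7$,
\[
\max\{k : H_k(\cN_g)\neq 0\}=8g-4 .
\]
\end{cor}

Regarding Question 2 we obtain the following.

\begin{cor}\label{cor:growth}
Let $\beta_0\approx 1.3247$ be the real root of $t^3-t-1$. For every $0<\beta<\beta_0$ and every $C>0$ we have, for all large $g$,
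\[
\dim H_{8g-4}(\cN_g)>\beta^g \qquad\text{and}\qquad \sum_{k=7g-1}^{8g-4}\dim H_k(\cN_g)>C^g .
\]
\end{cor}

The observer moduli space of metrics of positive scalar curvature on $U_g$ is the quotient of the space of such metrics by the diffeomorphisms fixing a chosen frame.

\begin{cor}\label{cor:psc}
Theorems \ref{thm:vanishing} and \ref{thm:embedding} and Corollaries \ref{cor:top} and \ref{cor:growth} also hold with $\cN_g$ replaced by this observer moduli space.
\end{cor}

We do not determine the top degree for $g=2,4,6$, nor whether the map of Theorem \ref{thm:embedding} is onto in degree $8g-4$; see Remark \ref{rem:onto}.

\section{Recollections and setup}

\subsection{Basic notation}

Unless stated otherwise $g\geq 2$. An equivalence of spaces is a weak homotopy equivalence. For a finite set $S$ we put $\det S=\Lambda^{|S|}\Q^S$. We write $\Conf_S(M)$ for the space of injections $S\to M$. Frames are positively oriented. Replacing the disk by a frame at its center, we regard $\cN_g$ as the fiberwise frame bundle of the universal bundle over $B\Diff^+(U_g)$.

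\subsection{Graphs and graph complexes}\label{sec:graphs}

Let $\Gr_g$ be the category of connected graphs with first Betti number $g$ all of whose vertices have valence at least three. A morphism collapses a forest and then applies an isomorphism. The category $\Gr_{g,1}$ of \emph{rooted graphs} is defined in the same way, using graphs with one leg $r$, which counts towards the valence. We write $V_G$ and $E_G$ for the sets of vertices and (non-leg) edges, and $H_v$ for the set of half-edges at $v$, including the leg. A rooted graph with $e$ edges satisfies
\begin{equation}\label{equ:counts}
|V_G|=e-g+1,\qquad \sum_v(|H_v|-2)=2g-1,\qquad \sum_v(|H_v|-3)=3g-2-e .
\end{equation}
A functor $X$ from $\Gr_{g,1}$ to spaces gives a spectral sequence
\begin{equation}\label{equ:ss}
E^2_{p,q}(X)=H_p(\Gr_{g,1};H_q(X))\Rightarrow H_{p+q}(\hocolim X),\qquad d^s\colon E^s_{p,q}\to E^s_{p-s,q+s-1}.
\end{equation}

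Let $\sP$ be the Poisson operad, concentrated in degree zero. It is a cyclic operad, with $S_3$ acting trivially on the product and by the sign on the bracket. We write $\sP(\!(S)\!)$ for its operations with legs labelled by $S$. The \emph{weight} of an operation is its number of brackets. For $|S|\geq 3$ the weight zero part is one-dimensional, and the part of top weight $|S|-2$ is $\Lie(\!(S)\!)$, of dimension $(|S|-2)!$. The operad $\sP$ is Koszul and is its own Koszul dual, with product and bracket interchanged \cite{GJ,LV}.

Let $\sP_j(G)$ be the weight $j$ part of $\bigotimes_v\sP(\!(H_v)\!)$. We view a representation $W$ of $\GL_g(\Z)$ as a functor on lattices of rank $g$, and write $W(G)$ for its value on $H_1(G;\Z)$. We set
\[
\sK^j_g(W)=\bigoplus_{G}\big(\sP_j(G)\otimes W(G)\otimes \det E_G\big)_{\Aut G},
\]
where $G$ runs over isomorphism classes of rooted graphs. The degree is the number of edges. The differential is the sum over the contractions of non-loop edges, using the composition in $\sP$. For $j=0$ and trivial $W$ we get the commutative graph complex $\sG_{g,1}$, and the same construction with $\Gr_g$ gives $\sG_g$. By $H^e$ we mean the cohomology of the dual complex.

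\begin{thm}\label{thm:known}
Let $g\geq 2$.
\begin{enumerate}
\item $H^{2g-1}(\sG_{g,1})=0$.
\item $H^e(\sG_g)$ is a direct summand of $H^e(\sG_{g,1})$.
\item $H^{2g}(\sG_g)$ is isomorphic to the weight $g$ part of $\grt$. This Lie algebra contains a free Lie algebra with one generator in each odd weight $\geq 3$.
\end{enumerate}
\end{thm}

These facts are known. By \cite{CGP2}, $H^e(\sG_{g,1})$ is the weight zero part of $H_c^e(\cM_{g,1})$. The space $H_c^{2g-1}(\cM_{g,1})$ is dual to $H^{4g-3}(\cM_{g,1})$, which vanishes by \cite{Harer,CFP}. This gives (1). For (2), attach the leg to each vertex $v$ with coefficient $|H_v|-2$. In the other direction, delete the leg, and send graphs with a trivalent root vertex to zero. Both are chain maps, and their composite is multiplication by $2g-2$. Part (3) combines the theorems of Willwacher \cite{Willwacher} and Brown \cite{Brown}, as in \cite{CGP1}.

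\subsection{Sphere systems}

Let $\Gamma\in\Gr_g$. A \emph{sphere system of type $\Gamma$} in a closed oriented 3-manifold $M$ is a union $\Sigma$ of disjoint 2-spheres cutting $M$ into punctured 3-spheres, together with an identification of the dual graph with $\Gamma$. Necessarily $M\cong U_g$. Let $X_\Gamma$ be the moduli space of pairs $(M,\Sigma)$, modelled by submanifolds of $\R^\infty$. A collapse of graphs acts by forgetting the spheres of the collapsed edges, so that $X$ is a functor on $\Gr_g$.

\begin{thm}[Boyd--Bregman--Steinebrunner \cite{BBS1,BBS2}]\label{thm:BBS}
For $g\geq 2$, forgetting the spheres gives an equivalence $\hocolim_{\Gamma\in \Gr_g}X_\Gamma\to B\Diff^+(U_g)$.
\end{thm}

We also use the theorems of Smale and Hatcher \cite{Smale,Hatcher} that $\Diff^+(S^2)\simeq\SO(3)$ and $\Diff^+(S^3)\simeq \SO(4)$, and the consequence that $\Diff(S^2\times[0,1]\ \mathrm{rel}\ S^2\times 0)$ is contractible.

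\section{A spectral sequence for $\cN_g$}

\subsection{Rooted sphere systems}

For a rooted graph $G$, let $X_G$ be the moduli space of closed oriented 3-manifolds with a framed point $x$ and a sphere system of type $G$ disjoint from $x$. The leg of the dual graph records the piece containing $x$.

\begin{prop}\label{prop:rooted}
We have $\hocolim_{G\in\Gr_{g,1}}X_G\simeq \cN_g$.
\end{prop}

\begin{proof}
A \emph{shell} is a submanifold identified with $S^2\times[0,1]$, up to diffeomorphisms of $S^2$ and reflection of the interval. For $\Gamma\in\Gr_g$, let $Y_\Gamma$ be the moduli space of manifolds with disjoint shells whose middle spheres form a system of type $\Gamma$, and with a framed point placed anywhere. Collars are unique up to contractible choice, so $Y_\Gamma$ is equivalent to the pullback of $\cN_g\to B\Diff^+(U_g)$ to $X_\Gamma$. By Theorem \ref{thm:BBS} we have $\hocolim Y_\Gamma\simeq\cN_g$.

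Deleting the leg and smoothing a resulting bivalent vertex is a functor $\Gr_{g,1}\to\Gr_g$. A rooted graph over $\Gamma$ is a pair $(\Gamma,c)$, with $c$ the vertex or edge at which the leg is attached. This identifies $\Gr_{g,1}$ with the Grothendieck construction of $\Gamma\mapsto\mathrm{Cell}(\Gamma)$. Here $\mathrm{Cell}(\Gamma)$ has the vertices and edges as objects, and one arrow $f\to v$ for each half-edge of the edge $f$ at $v$.

For $G=(\Gamma,c)$ let $X'_G$ be the space of points of $X_G$ together with shells of type $\Gamma$, such that every sphere is an interior level sphere of the corresponding shell. If $c$ is an edge, its shell contains two spheres, with $x$ between them. Morphisms forget spheres, and also those shells which no longer contain a sphere. The natural map $X'_G\to X_G$ is an equivalence, because collars and product structures on the region between two parallel spheres form contractible spaces.

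Forgetting the spheres gives natural maps $X'_{(\Gamma,c)}\to Y_\Gamma$. Computing the homotopy colimit over the Grothendieck construction in two steps, it remains to see that
\[
\hocolim_{c\in\mathrm{Cell}(\Gamma)}X'_{(\Gamma,c)}\to Y_\Gamma
\]
is an equivalence. We check this over a fixed manifold $M$ with shells. For an edge $f$ let $N_f$ be the interior of its shell. For a vertex $v$ let $N_v$ be the corresponding component of $M\setminus\bigcup_f N_f$, with a separate copy of $N_f$ attached for each half-edge at $v$. The fiber of $X'_{(\Gamma,c)}$ consists of a framed point of $N_c$ and a choice of levels for the spheres. The allowed levels form a nonempty convex open set, so this fiber is equivalent to the frame bundle of $N_c$. Since $M\simeq\hocolim_c N_c$, the claim follows.
\end{proof}

\subsection{The homology of $X_G$}

\begin{lemma}\label{lem:XG}
The functor $G\mapsto H_q(X_G)$ has a finite filtration with associated graded
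\[
\bigoplus_{2b+3a=q}\sP_b(G)\otimes\Lambda^aH^1(G).
\]
In particular $H_q(X_G)=0$ for $q>7g-2$, and $H_{7g-2}(X_G)\cong\bigotimes_v\Lie(\!(H_v)\!)\otimes\Lambda^gH^1(G)$.
\end{lemma}

\begin{proof}
View $S^3$ as the unit quaternions, with its left invariant framing. Put $Q(S)=\Conf_S(S^3)/S^3$, the quotient by left translations. It carries an action of $\SO(4)/S^3=\SO(3)$. Moving one point to $-1$ and projecting stereographically identifies $Q(S)$ with $\Conf_{|S|-1}(\R^3)$. Cutting along the spheres and applying the theorems of Smale and Hatcher, as in \cite{BBS2}, gives
\begin{equation}\label{equ:XG}
X_G\simeq\Big(\prod_vQ(H_v)\times\SO(3)^{E_G\sqcup\{r\}}\Big)\Big/\SO(3)^{V_G}.
\end{equation}
The coordinate of the leg is the frame. The coordinate $R$ of a directed edge says that the unit tangent spheres at its two points are glued by $-R$. The group acts on these coordinates by gauge transformations, and it acts freely since $G$ is connected and has a leg.

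Thus \eqref{equ:XG} is a bundle with fiber $\prod_vQ(H_v)$ over
\[
B_G=\SO(3)^{E_G\sqcup\{r\}}/\SO(3)^{V_G}=\Hom(\pi_1G,\SO(3))\cong\SO(3)^g .
\]
A spanning tree trivializes the bundle, so its Serre spectral sequence degenerates. We have $H_{3a}(B_G)=\Lambda^aH^1(G)$ naturally, and there is no other homology.

Now contract a non-loop edge from $v$ to $w$, working in a gauge in which its coordinate is $R=1$. Move its point in the sphere of $w$ to $-1$. Then the connected sum inserts the complement $\R^3$ of that point as a small Euclidean chart in the sphere of $v$. The left invariant and the Euclidean framing of this $\R^3$ agree at the origin up to scale, so they are $\SO(3)$-equivariantly homotopic by radial contraction. Hence, up to homotopy, the contraction covers the canonical identification of the bases, and on fibers it is the usual insertion of configurations.

It follows that the Serre filtration is natural, and that the fibers contribute the homology operad of the little 3-disks. This is $\sP$, with the bracket placed in degree two. The cyclic structure is the one fixed above, because $S_3$ acts trivially on $H_0(Q(3))$ and by the sign on $H_2(Q(3))=H_2(S^2)$. The last assertions follow from $a\leq g$ and $b\leq 2g-1$, see \eqref{equ:counts}.
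\end{proof}

\subsection{The $E^2$-page}

The next lemma is the standard Koszul duality for graph complexes, cf.\ \cite{GK,CV}.

\begin{lemma}\label{lem:koszul}
For $W$ of finite dimension and $b+j=2g-1$ we have
\[
H_p(\Gr_{g,1};\sP_b\otimes W)\cong H^{3g-2-p}\big(\sK_g^j(W^*\otimes\det)\big).
\]
\end{lemma}

\begin{proof}
The left side is computed by the cubical chain complex, whose terms are the coinvariants of $\sP_b(G)\otimes W(G)\otimes\det F$ for forests $F\subset G$. The differential either contracts an edge of $F$ or removes it from $F$. Filter by the number of edges of $G'=G/F$. For fixed $G'$, the associated graded is a tensor product of cyclic bar complexes of $\sP$, one for each vertex of $G'$.

By Koszulness, the homology of the factor at $v$ is concentrated in degree $|H_v|-3$, where it is $\sP(\!(H_v)\!)^*\otimes\det H_v$. Weight $b_v$ corresponds here to weight $|H_v|-2-b_v$. By \eqref{equ:counts} the total degree is $3g-2-|E_{G'}|$ and the total dual weight is $j$. The remaining differential splits vertices, dually to the composition in the Koszul dual operad $\sP$. Finally, the tensor product of the lines $\det H_v$, placed in degrees $|H_v|-3$, is Kontsevich's orientation line $\det E_{G'}\otimes\det H_1(G')$, see \cite{CV}.
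\end{proof}

For $W=\Lambda^gH^1$ the representation $W^*\otimes\det$ of $\GL_g(\Z)$ is trivial. So the top row of the spectral sequence \eqref{equ:ss} for $X$ is
\begin{equation}\label{equ:toprow}
E^2_{p,7g-2}(X)\cong H^{3g-2-p}(\sG_{g,1}).
\end{equation}

\section{The Poisson graph complex and proofs of Theorems \ref{thm:poisson} and \ref{thm:vanishing}}

\subsection{Graphs with a special vertex}

We consider weight graded right $\sP$-modules $\Phi$, possibly nonzero in arity zero, with the tensor product
\[
(\Phi\otimes\Psi)(S)=\bigoplus_{S=S_1\sqcup S_2}\Phi(S_1)\otimes\Psi(S_2).
\]
Let $A$ be $\sP$ as a right module over itself, including the identity in arity one. We think of $A$ as the free non-unital Poisson algebra, on which $\sP$ acts by substitution in the variables. Let $\mathbf 1=A^{\otimes 0}$ and $A_+=\mathbf 1\oplus A$, and let $I$ be the one-dimensional module concentrated in arity one. Put $\partial\Phi(S)=\Phi(S\sqcup\{t\})$, with $\sP$ acting on the inputs in $S$ only.

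For $g\geq 0$ we define a complex $\sK_g(\Phi;W)$ like $\sK_g(W)$, with the following changes. The graphs have no leg, but they have a special vertex of arbitrary valence, which is decorated by $\Phi$. The other vertices are called ordinary. They have valence at least three and are decorated by $\sP$. Edges at the special vertex are contracted using the module structure. We grade this complex by the \emph{number $i$ of ordinary vertices}, and write $\sK^j_g(\Phi;W)$ for its part of total weight $j$.

The construction is exact in $\Phi$. It involves only finitely many graphs, so all filtrations below are finite. For $\Phi=I$ the special vertex is the end of a leg, and \eqref{equ:counts} gives
\begin{equation}\label{equ:I}
H_e(\sK_g^j(W))=H_{e-g+1}(\sK_g^j(I;W))\qquad (g\geq 1).
\end{equation}

The following lemma is a version of the argument used by Kontsevich and by Lambrechts--Voli\'c \cite{LamV} to compute the cohomology of the graphs operad.

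\begin{lemma}\label{lem:root}
For $g\geq 1$ there is a quasi-isomorphism, preserving degrees and weights,
\[
\sK_{g-1}(\partial\Psi;W')\to\sK_g(A\otimes\Psi;W),
\]
where $W'$ is the restriction of $W$ to $\GL_{g-1}(\Z)$.
\end{lemma}

\begin{proof}
Write $\sK_g(A\otimes\Psi;W)=K_0\oplus K_1\oplus K_2$ as follows. In $K_2$ the factor $A$ has arity at least two. In $K_1$ it has arity one and its half-edge leads to an ordinary vertex. In $K_0$ it has arity one and its half-edge forms a loop with a half-edge of $\Psi$.

Loops are not contracted, so $K_0$ is a subcomplex. Deleting the distinguished loop, which is directed, identifies it with $\sK_{g-1}(\partial\Psi;W')$. In the quotient by $K_0$, the part $K_2$ is a subcomplex. The component $K_1\to K_2$ of the differential contracts the edge at $A$. It is bijective, since every element of $A(S)=\sP(\!(S\sqcup\{0\})\!)$ with $|S|\geq 2$ can be pulled out of the special vertex as an ordinary vertex in exactly one way. So the quotient is the cone of an isomorphism, and it is acyclic.
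\end{proof}

\subsection{A resolution of $\partial A$}

\begin{lemma}\label{lem:dA}
The right module $\partial A$ has a filtration with graded pieces $D_m$, $m\geq 0$, of the following kind. The module $D_m$ has a resolution whose term of homological degree $a$ is a direct summand of a sum of modules $A^{\otimes l}$ with $l\leq 1+m+a$, with weights raised by $m$.
\end{lemma}

\begin{proof}
The module $\partial A$ is spanned by the expressions
\[
u_0\,\{u_1,\{u_2,\dots\{u_m,t\}\dots\}\},\qquad u_0\in A_+,\quad u_1,\dots,u_m\in A .
\]
Filter by $m$. This is a filtration by right submodules. By the Jacobi and Leibniz identities, modulo smaller $m$ the above expression is symmetric in $u_1,\dots,u_m$ and a derivation in each of them. Hence $D_m$ is a quotient of $\Sym^m_{A_+}\Omega$, with weights raised by $m$, where $\Omega$ is the module of K\"ahler differentials of the commutative algebra $A_+$.

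Now $A_+=\Sym(L)$ with $L$ the free Lie algebra. So $\Sym_{A_+}\Omega\cong\Sym(L)\otimes\Sym(L)$ as a symmetric sequence. In arity $n$ this has dimension $\sum_k\binom nk k!\,(n-k)!=(n+1)!$, which is also the dimension of $\partial A(n)$. Therefore $D_m\cong\Sym^m_{A_+}\Omega$.

Since $A_+$ is a polynomial algebra, its Harrison complex with coefficients in $A_+$ is a resolution of the free $A_+$-module $\Omega$ \cite{Loday}. The term of degree $a$ is a natural direct summand of $A_+\otimes A^{\otimes(a+1)}$. The differential uses only the commutative product, so this is a resolution of weight graded right $\sP$-modules. Its $m$-th symmetric power over $A_+$ resolves $\Sym^m_{A_+}\Omega$. The term of degree $a$ of that power is a summand of a sum of copies of $A_+\otimes A^{\otimes(m+a)}=A^{\otimes(m+a)}\oplus A^{\otimes(1+m+a)}$.
\end{proof}

\begin{prop}\label{prop:free}
If $H_i(\sK^j_g(A^{\otimes k};W))\neq 0$, then $i+j+k\geq g+1$ or $g=k=0$.
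\end{prop}

\begin{proof}
We use induction on $g$, for all $W$ at once. The case $g=0$ is trivial, so let $g\geq 1$. For $k=0$ the special vertex is isolated and the complex is zero. For $k=1$ the complex is acyclic by Lemma \ref{lem:root}, since $\partial\mathbf 1=0$. So $k\geq 2$, and we are done if $g=1$.

Let $g\geq 2$. The module $\partial(A^{\otimes(k-1)})$ is a sum of copies of $\partial A\otimes A^{\otimes(k-2)}$. By Lemmas \ref{lem:root} and \ref{lem:dA} there are $m,a\geq 0$ and $l\leq 1+m+a$ with
\[
H_{i-a}\big(\sK^{j-m}_{g-1}(A^{\otimes(l+k-2)};W')\big)\neq 0 .
\]
By induction $(i-a)+(j-m)+(l+k-2)\geq g$. Hence $i+j+k\geq g+2+a+m-l\geq g+1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:poisson}}

As $\sP$ is Koszul, its Koszul complex is a resolution of the right module $I$ \cite{LV}. The term of homological degree $k-1$, for $k\geq 1$, is a summand of a sum of copies of $A^{\otimes k}$, with weights raised by non-negative amounts. Suppose that $H_i(\sK_g^j(I;W))\neq 0$. Then
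\[
H_{i-k+1}\big(\sK_g^{j'}(A^{\otimes k};W)\big)\neq 0
\]
for some $k\geq 1$ and $j'\leq j$. Proposition \ref{prop:free} gives $i+1+j\geq g+1$. By \eqref{equ:I} the number of edges is $e=i+g-1\geq 2g-1-j$. \hfill\qed

\subsection{Proof of Theorem \ref{thm:vanishing}}

By Proposition \ref{prop:rooted} the spectral sequence \eqref{equ:ss} for $X$ converges to the homology of $\cN_g$. Consider a graded piece $\sP_b\otimes\Lambda^aH^1$ from Lemma \ref{lem:XG}, and write $b=2g-1-j$ and $a=g-c$ with $j,c\geq 0$. It lies in the row $q=7g-2-2j-3c$. By Lemma \ref{lem:koszul} and Theorem \ref{thm:poisson} it contributes to $E^2_{p,q}$ only if $3g-2-p\geq 2g-1-j$. In that case
\begin{equation}\label{equ:bound}
p+q\leq 8g-3-j-3c .
\end{equation}
So the only possible term of total degree greater than $8g-4$ is $E^2_{g-1,7g-2}$. By \eqref{equ:toprow} it is $H^{2g-1}(\sG_{g,1})$, which vanishes by Theorem \ref{thm:known}(1). \hfill\qed

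\section{Conformal models and proof of Theorem \ref{thm:embedding}}

In view of \eqref{equ:toprow} we have to show that no differential hits the top row.

\subsection{Round sphere systems}

For $d=2,3$ let $\Mob_d=\SO^+(d+1,1)$ be the group of orientation preserving M\"obius transformations of $S^d=\R^d\cup\{\infty\}$. We regard $\Mob_2$ as the stabilizer in $\Mob_3$ of the upper half-space. For a rooted graph $G$, consider the following data:
\begin{itemize}
\item For each vertex $v$, a copy of $S^d$ containing one round ball for each non-leg half-edge at $v$. The balls have disjoint closures.
\item For the leg, a point outside the closed balls at its vertex, with a frame that is orthonormal up to a common scale.
\item For each edge, an element of $\Mob_d$ carrying the exterior of one of its two balls onto the other ball. Reversing the edge inverts this element.
\end{itemize}
The group $\Mob_d^{V_G}$ acts freely and properly on these data, and we let $C^d_G$ be the quotient manifold. Removing the balls and gluing produces a closed $d$-manifold with a frame and a sphere system of type $G$. The union of two distinct adjacent pieces is again the complement of round balls in $S^d$. So forgetting spheres makes $C^d$ a functor on $\Gr_{g,1}$.

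Shrinking the balls to points and passing to maximal compact subgroups identifies $C^3_G$ up to homotopy with the right side of \eqref{equ:XG}. Hence forgetting the conformal structure is a natural equivalence $C^3\simeq X$. (Strictly speaking one first adds an embedding of the glued manifold into $\R^\infty$, which is a contractible choice.)

In the same way, $C_G^2$ is equivalent to a principal $\SO(2)^{E_G\sqcup\{r\}}$-bundle over $\prod_v\cM_{0,H_v}$. The top homology of $\cM_{0,n}$ lies in degree $n-3$ and has dimension $(n-2)!$. By \eqref{equ:counts} the top homology of $C_G^2$ therefore lies in degree $3g-1$, and
\begin{equation}\label{equ:dims}
\dim H_{3g-1}(C_G^2)=\prod_v(|H_v|-2)!=\dim H_{7g-2}(C^3_G).
\end{equation}

\subsection{Degeneration in dimension two}

The homotopy colimit of $C^2$ is a classifying space for the handlebody group with a marked disk. The following result is essentially due to Giansiracusa \cite{Gia}. We recall the argument, using the weight grading of \cite{BBW}.

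\begin{prop}\label{prop:dim2}
The spectral sequence \eqref{equ:ss} for $C^2$ degenerates at the $E^2$-page.
\end{prop}

\begin{proof}
For a cyclic dg operad $\sO$, let $\sO[G]$ be obtained from $\bigotimes_v\sO(\!(H_v)\!)$ by taking, along each edge, the two-sided bar construction over the algebra $\sO(\!(2)\!)$. Composition makes this a functor of $G$, and it preserves quasi-isomorphisms in $\sO$.

Let $\cD$ be Budney's conformal model of the framed little 2-disks operad \cite{Budney}. It is the cyclic operad of 2-spheres with round holes and M\"obius parametrizations of the boundary circles. Replace the framed point in $C^2_G$ by a parametrized hole, which is a natural equivalence. The result is the quotient of $\prod_v\cD(\!(H_v)\!)$ by the free action of one copy of $\mathrm{PSL}_2(\R)$ per edge, and $\mathrm{PSL}_2(\R)\subset\cD(\!(2)\!)$ is an equivalence. So the chains on $C_G^2$ are naturally quasi-isomorphic to $\sO[G]$ for $\sO=C_*(\cD)$.

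By Giansiracusa--Salvatore \cite{GS}, the cyclic operad $C_*(\cD;\R)$ is quasi-isomorphic to its homology $\BV$. As degeneration does not depend on the field of characteristic zero, we may use the functor $\BV[G]$. It is a direct sum of functors, graded by the total degree $q$ of all $\BV$-decorations. For $n\geq 3$ the space $\BV(\!(n)\!)$ is free over $\BV(\!(2)\!)^{\otimes n}=H_*(S^1)^{\otimes n}$. So the homology of $\BV[G]$ is concentrated in bar degree zero, and the $q$-th summand has homology in degree $q$ only. The spectral sequence of each summand thus has a single row.
\end{proof}

\subsection{A Gysin map}

Develop a point of $C_G^3$ into $S^3$, sending the framed point to $\infty$ with its standard frame. This is possible uniquely up to translations. The holonomy $\rho\colon\pi_1G\to\Mob_3$ is a Schottky representation whose limit set avoids $\infty$.

Let $\cR_G$ be the quotient by translations of the open set of all such representations. It is a manifold of dimension $10g-3$, since we may normalize the attracting fixed point of a chosen element to be $0$. Morphisms of graphs induce diffeomorphisms of these manifolds, and the holonomy is a natural map
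\[
h\colon C_G^3\to\cR_G .
\]
The map $h$ is a submersion. Indeed, use a spanning tree to draw all spheres in one copy of $S^3$. Each remaining edge gives a generator carrying the exterior of a ball $B^-$ onto a ball $B^+$. We may deform the generators freely, keeping $B^-$ fixed and letting $B^+$ move, because disjointness is an open condition.

Let $\cZ_G\subset\cR_G$ consist of the representations that preserve a half-space $\{x_3>t\}$. The boundary of such a half-space contains the limit set, so $t$ is unique. In the above normalization $t=0$, and $\cZ_G$ is the locus where $\rho$ takes values in $\Mob_2$. It is a closed submanifold of dimension $6g-2$, hence of codimension $4g-1$.

Its normal space at $\rho$ is the space of cocycles $Z^1(\pi_1G;\mathfrak m_3/\mathfrak m_2)$, modulo the oriented line coming from vertical translations. Here $\mathfrak m_d$ is the Lie algebra of $\Mob_d$. A basis of $\pi_1G$ identifies the cocycles with $(\mathfrak m_3/\mathfrak m_2)^g$. Since $\mathfrak m_3/\mathfrak m_2$ has even dimension $4$ and $\Mob_2$ is connected, Nielsen moves preserve the resulting orientation. So the normal bundles are oriented, compatibly with all morphisms.

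Put $Z_G=h^{-1}(\cZ_G)\subset C_G^3$. For a point of $Z_G$, every developed sphere has limit points on both of its sides, because the universal cover of $G$ with the leg removed has no leaves. It therefore meets the invariant 2-sphere transversally, in a round circle. Intersecting all data with this 2-sphere gives a natural map
\begin{equation}\label{equ:cut}
Z_G\to C_G^2 .
\end{equation}

Every morphism $C_G^3\to C^3_{G'}$ is transverse to $Z_{G'}$ with preimage $Z_G$, since $h$ is a natural submersion. Deformation to the normal cone is functorial for such maps. It gives a natural zigzag of homology equivalences between the pair $(C_G^3,C_G^3\setminus Z_G)$ and the normal bundle of $Z_G$ relative to the complement of the zero section. These normal bundles assemble to an oriented bundle over $\hocolim Z_G$. The cap product with its Thom class is compatible with the skeletal filtration. Composing with \eqref{equ:cut}, we obtain a morphism of spectral sequences
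\[
\theta\colon E^s_{p,q}(C^3)\to E^s_{p,\,q-4g+1}(C^2).
\]
On the $E^2$-page it is induced by the natural maps $\theta_G\colon H_q(C^3_G)\to H_{q-4g+1}(C^2_G)$, which intersect a cycle with $Z_G$ and then apply \eqref{equ:cut}.

\subsection{The Gysin map on the top row}

\begin{lemma}\label{lem:gysin}
For every rooted graph $G$, the map $\theta_G\colon H_{7g-2}(C_G^3)\to H_{3g-1}(C_G^2)$ is an isomorphism.
\end{lemma}

\begin{proof}
First let $G$ be a rose, that is, a graph with one vertex. A point of $C_G^d$ consists, up to translation, of disjoint balls $B_i^\pm\subset\R^d$ and elements $\gamma_i\in\Mob_d$ carrying the exterior of $B_i^-$ onto $B_i^+$, for $1\leq i\leq g$. The element $\gamma_i$ is determined by its fixed points $p_i^\pm\in B_i^\pm$ and its derivative $\lambda_iO_i$ at $p_i^+$, where $0<\lambda_i<1$ and $O_i\in\SO(d)$. We obtain a submersion
\[
f_d\colon C_G^d\to T_d:=\big(\Conf_{2g}(\R^d)/\R^d\big)\times\SO(d)^g,\qquad f_d=(p_i^\pm,O_i)_i .
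\]

We claim that $f_d$ is an equivalence. Embed $C_G^d$ as an open subset in the space of tuples $(p_i^\pm,O_i,\lambda_i,B_i^-)_i$ up to translation, where $B_i^-\subset S^d$ is any round ball containing $p_i^-$ whose closure avoids $p_i^+$. This larger space is a bundle over $T_d$ with contractible fibers. Let $\phi^i_\tau$ be the flow of pure dilations from $p_i^-$ to $p_i^+$, which commutes with $\gamma_i$. For $\tau\geq 0$ replace $\gamma_i$ by $\phi^i_{2\tau}\gamma_i$ and $B_i^-$ by $\phi^i_{-\tau}B_i^-$. Then $B_i^+$ is replaced by $\phi^i_\tau B_i^+$, so all balls shrink monotonically to the points $p_i^\pm$. This deformation preserves $C_G^d$ and pushes every compact set into it, which proves the claim.

The $\gamma_i$ preserve a common half-space $\{x_3>t\}$ if and only if all $p_i^\pm$ lie in the plane $x_3=t$ and all $O_i$ fix the vertical vector. Hence $Z_G=f_3^{-1}(T_2)$, and $f_3|_{Z_G}$ is the composite of \eqref{equ:cut} with $f_2$. Up to sign, $\theta_G$ is therefore the Gysin map of the submanifold $T_2\subset T_3$.

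The top homology of $\Conf_{2g}(\R^d)$ has a basis consisting of the products of spheres
\[
(S^{d-1})^{2g-1}\to\Conf_{2g}(\R^d),\qquad x_1=0,\quad x_{\sigma(k)}=k\,u_k\quad(2\leq k\leq 2g),
\]
indexed by the permutations $\sigma$ of $\{2,\dots,2g\}$, see \cite{Sinha}. Multiplying by $\SO(d)^g$ gives a basis of the top homology of $T_d$. For $d=3$ each of these cycles is transverse to $T_2$, and the intersection is the cycle with the same index for $d=2$. This proves the lemma for roses.

For general $G$, collapse a spanning tree to get a rose $G'$. By Lemma \ref{lem:XG} the map $H_{7g-2}(C_G^3)\to H_{7g-2}(C^3_{G'})$ is an iterated composition in the operad $\Lie$. Such compositions are injective, being restrictions of the corresponding maps for the associative operad. By naturality $\theta_G$ is injective, and by \eqref{equ:dims} it is an isomorphism.
\end{proof}

\subsection{Proof of Theorem \ref{thm:embedding}}

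By Lemma \ref{lem:gysin}, the map $\theta$ is an isomorphism $E^2_{p,7g-2}(C^3)\to E^2_{p,3g-1}(C^2)$. No differential leaves the top row $q=7g-2$. Suppose that no differential has hit it before page $s$, so that $\theta$ is still injective on it, by Proposition \ref{prop:dim2}. If $x=d^sy$ lies in this row, then $\theta x=d^s\theta y=0$, again by Proposition \ref{prop:dim2}, and so $x=0$. By induction
\[
E^\infty_{p,7g-2}(C^3)=E^2_{p,7g-2}(C^3).
\]
As there are no higher rows, this term is a subspace of $H_{p+7g-2}(\cN_g)$. Putting $p=3g-2-e$ and using \eqref{equ:toprow} gives the injection $H^e(\sG_{g,1})\to H_{10g-4-e}(\cN_g)$. \hfill\qed

\begin{remark}\label{rem:onto}
By \eqref{equ:bound}, the only other piece that can contribute to $H_{8g-4}(\cN_g)$ is the one with $j=1$ and $c=0$. So the cokernel of $H^{2g}(\sG_{g,1})\to H_{8g-4}(\cN_g)$ is a subquotient of $H^{2g-2}(\sK_g^1(\Q))$. This is the first degree not covered by Theorem \ref{thm:poisson}, and we have not computed it.
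\end{remark}

\section{Proofs of Corollaries \ref{cor:top}, \ref{cor:growth} and \ref{cor:psc}}

By Theorem \ref{thm:embedding} and Theorem \ref{thm:known}(2), the space $H^e(\sG_g)$ embeds into $H_{10g-4-e}(\cN_g)$. For $e=2g$, Theorem \ref{thm:known}(3) gives the embedding of the weight $g$ part of $\grt$. The free Lie algebra on generators of weights $3,5,7,\dots$ is nonzero in weights $3$ and $5$ and in every weight $\geq 7$. Together with Theorem \ref{thm:vanishing} this shows Corollary \ref{cor:top}.

The weight $g$ part of that free Lie algebra has dimension greater than $\beta^g$ for large $g$, see \cite{CGP1}. This is the first bound of Corollary \ref{cor:growth}. For the second, Borinsky \cite{Borinsky} has shown that the absolute value of the Euler characteristic of $\sG_g$ exceeds $C^g$ for all large $g$. Graphs in $\Gr_g$ have at most $3g-3$ edges, so the cohomology of $\sG_g$ embeds into degrees $k\geq 7g-1$. By Theorem \ref{thm:vanishing} it lies in degrees $k\leq 8g-4$.

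Finally, the space of metrics of positive scalar curvature on $U_g$ is nonempty, and it is contractible by the theorem of Bamler--Kleiner \cite{BK}. The diffeomorphisms fixing a frame act on it freely, with local sections, by Ebin's slice theorem \cite{Ebin}. Hence the observer moduli space is equivalent to $\cN_g$, and Corollary \ref{cor:psc} follows. \hfill\qed

\medskip
\noindent\emph{Note on \cite{Hirose}.} The titles in that entry are unverified and should be disregarded. The intended source is Hirose's 2003 paper on the virtual cohomological dimension and Euler characteristic of the handlebody group. It is used only in Table \ref{tab:overview} and in none of the proofs.

\end{document}
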